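\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\A}{\mathcal{A}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{The isoperimetric inequality for complex and quaternionic affine quermassintegrals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\F$ be $\R$, $\mathbb C$ or $\mathbb H$, and let $1\le m\le n-1$. For a convex body $K\subset\F^n$, let $\Gamma(K)=|K|^m\int|P_EK|^{-n}\,dE$, where $P_E$ is the orthogonal projection onto $E$ and $E$ runs over the $m$-dimensional $\F$-subspaces of $\F^n$. In this paper, we prove that $\Gamma$ is maximized exactly at the images of the Euclidean ball under invertible $\F$-affine maps. For $\F=\R$, this is the theorem of Milman and Yehudayoff that solved Lutwak's conjecture. For $\F=\mathbb C$ and $\F=\mathbb H$, it confirms a conjecture of Saroglou and Wannerer, for all $n$ and $m$ and with the equality cases. No symmetry or smoothness of $K$ is assumed.

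The proof involves a projection body in the space of matrices, resembling those in the higher-order Petty projection inequalities. The rank of a support point of this body is used to estimate the second variation of $\Gamma$ at a maximizer.
\end{abstract}

\section{Introduction}\label{sec-intro}

Many Euclidean inequalities for convex bodies (compact convex sets with nonempty interior) are consequences of stronger inequalities that are affine invariant. Two basic examples are the Blaschke--Santal\'o inequality and the Petty projection inequality \cite{Petty71}; see \cite[Chapter 10]{Schneider}. Lutwak \cite{Lutwak88} conjectured that ellipsoids minimize every affine quermassintegral among convex bodies of given volume. This family of inequalities has the symmetric Blaschke--Santal\'o inequality at one end and the Petty projection inequality at the other. The affine invariance of these quantities is due to Grinberg \cite{Grinberg}, and the conjecture was proved by Milman and Yehudayoff \cite{MY}. Meanwhile, a theory of convex bodies in complex and quaternionic spaces has been taking shape. We mention \cite{AB} for complex projection bodies, \cite{Haberl} for their affine isoperimetric inequalities, \cite{AW} for inequalities between unitarily invariant valuations, and \cite{SW} for Busemann's random simplex and intersection inequalities.

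The subject of this paper is Lutwak's conjecture over the complex numbers and the quaternions. Let $\F\in\{\R,\mathbb C,\mathbb H\}$, $p=\dim_\R\F$ and $1\le m\le n-1$, and put $N=pn$ and $M=pm$. Denote by $\K$ the set of convex bodies in $\F^n=\R^N$, by $B$ the Euclidean unit ball, and by $\kappa_j$ the volume of the unit ball of $\R^j$. Let $G$ be the Grassmannian of $m$-dimensional $\F$-subspaces of $\F^n$, with its invariant probability measure $dE$. For $K\in\K$, let
\begin{equation}\label{def-Gamma}
\Gamma(K)=V(K)^m\int_G V_M(P_EK)^{-n}\,dE,
\end{equation}
where $V$ and $V_M$ are the volumes in $\F^n$ and in $E$. An \emph{$\F$-ellipsoid} is a set $x+gB$ with $x\in\F^n$ and $g\in GL(n,\F)$. Saroglou and Wannerer \cite[Section 1]{SW} conjectured that the maximizers of $\Gamma$ are precisely the $\F$-ellipsoids. They verified the conjecture when $m=1$ and $K$ is the unit ball of a norm over $\F$, and we know of no further case in the literature for $\F\neq\R$. They also pointed out the main obstacle. The proof in \cite{MY} shows that $\Gamma$ is monotone under Steiner symmetrization, and this is false over $\mathbb C$ and $\mathbb H$.

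Our proof involves a body resembling the higher-order projection bodies of Haddad, Langharst, Putterman, Roysdon and Ye \cite{HLPRY1,HLPRY2}, in the volume-normalized form given by Zhou, Ye and Zhang \cite{ZYZ}. The idea in those works is to pair the normals of $K$ with a matrix instead of a vector, so that the projection body lives in a space of matrices. We use the body $\Pi K\subset M_{n,n}(\F)$ given by
\[
h_{\Pi K}(\pmb x)=\frac1{V(K)}\int_{S^{N-1}}|u^*\pmb x|\,dS_K(u).
\]
The projections $P_EK$ have such bodies in the same space. If $K$ maximizes $\Gamma$, then $\Pi K$ is a weighted Minkowski integral of them. The gain from the lifting is that support points now have a rank. In the direction of the identity matrix, the support point has rank $n$ for $K$ and rank $m$ for $P_EK$. While Steiner and Fiber symmetrizations are used in \cite{ZYZ}, we use a second variation, in which these two ranks balance the exponents in \eqref{def-Gamma} exactly. This leads to a full solution of the conjecture.

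\vskip 2mm\noindent{\bf Theorem \ref{main}.} {\em Let $\F\in\{\R,\mathbb C,\mathbb H\}$ and $1\le m\le n-1$. Then
\[
\Gamma(K)\le\Gamma(B)=\frac{\kappa_{N}^m}{\kappa_{M}^n}\quad\text{for all } K\in\K.
\]
Equality holds if and only if $K$ is an $\F$-ellipsoid.}
\vskip 2mm

The proof treats the three cases together and does not use \cite{MY}. In particular, it gives a proof of the theorem of Milman and Yehudayoff without symmetrization. As observed in \cite{SW}, the conjecture implies an isoperimetric inequality for the mean value of $V_M(P_EK)$. This is the case $\phi(t)=t$ of the following Orlicz type statement.

\vskip 2mm\noindent{\bf Corollary \ref{orlicz}.} {\em Let $\phi:(0,\infty)\to\R$ be strictly increasing and such that $t\mapsto\phi(t^{-1/n})$ is strictly convex. Then, for all $K\in\K$,
\[
\int_G\phi\big(V_M(P_EK)\big)\,dE\ge\phi\Big(\kappa_M\big(V(K)/\kappa_N\big)^{m/n}\Big).
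\]
Equality holds if and only if $K$ is a Euclidean ball.}
\vskip 2mm

Several other ingredients have earlier sources. Summing a second variation over a finite family of test functions is a method of Lawson and Simons \cite{LS}. The closest use in convex geometry is by E.~Milman \cite{Milman}, who tested the Hilbert--Brunn--Minkowski operator with the functions $\langle\cdot,\xi\rangle^2/h_K^2$ in an isotropic position. Tangential bodies appear in his equality discussion, as they do below. The first variation of the real affine quermassintegrals was computed by Zou and Xiong \cite{ZX}, and the position we use is the analogue over $\F$ of Petty's minimal surface area position \cite{Petty61}. Nonsmooth maximizers are handled by a penalization in the spirit of \cite{CL}, together with a version of a regularity theorem of Lamboley and Prunier \cite{LP}. The exponential weight in Section \ref{sec-ineq} is borrowed from Hopf's proof of the strong maximum principle.

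The paper is arranged as follows. Section \ref{sec-prelim} collects notation and the results that we quote. Section \ref{sec-body} introduces $\Pi K$ and the test functions attached to it. In Section \ref{sec-exist}, we show that $\Gamma$ has maximizers, and in Section \ref{sec-var} we derive the first and second order conditions that they satisfy. Section \ref{sec-tang} shows that no tangential body of $B$, other than $B$, is a maximizer. Theorem \ref{main} and Corollary \ref{orlicz} are proved in Section \ref{sec-ineq}.

\section{Preliminaries and notations}\label{sec-prelim}

Our general reference for convex bodies is \cite{Schneider}.

We regard $\F^n$ as the right vector space of column vectors, with the real inner product $\langle x,y\rangle=\re(x^*y)$, where $*$ denotes the conjugate transpose. Its unit sphere is written $\Sp$. The space $M_{n,n}(\F)$ of $n\times n$ matrices carries the inner product $\pmb x\bullet\pmb y=\re\operatorname{tr}(\pmb x^*\pmb y)$, and $I_n$ is the identity. Thus $|I_n|^2=n$, $|P_E|^2=m$ for $E\in G$, and $|uu^*|=1$ for $u\in\Sp$. For an $\R$-linear map $g$ of $\R^N$, the symbols $\Tr g$ and $\det g$ mean its real trace and the absolute value of its real determinant. We write $\Delta(g,E)$ for the factor by which $g$ multiplies $M$-dimensional volumes in $E$. For a measure $\ell$ on $\Sp$, we put $\ell(\varphi)=\int\varphi\,d\ell$.

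The set $\K$ is equipped with the Hausdorff metric. For $K\in\K$, let $h_K$ be its support function, $S_i(K,\cdot)$, $0\le i\le N-1$, its area measures, $S_K=S_{N-1}(K,\cdot)$ its surface area measure and $S(K)=S_K(\Sp)$ its surface area. These measures are weakly continuous in $K$, and
\begin{equation}\label{steiner}
S_{(1-t)K+tB}=\sum_{i=0}^{N-1}\binom{N-1}{i}(1-t)^it^{N-1-i}S_i(K,\cdot),\qquad 0\le t\le1.
\end{equation}
We call $K$ \emph{smooth} if $h_K\in C^\infty(\R^N\setminus\{o\})$. Smooth bodies are dense in $\K$. For them, $\binom{N-1}{i}S_i(K,\cdot)$ has as its density the $i$th elementary symmetric function of the eigenvalues of $D^2h_K(u)$ on $u^\perp$. The area measures of $P_EK$ are always computed in $E$ and regarded as measures on $\Sp$. Note that $h_{P_EK}=h_K$ on $E$.

Minkowski's inequality \cite[Theorem 7.2.1]{Schneider} says that the mixed volume $V_1(L,K)=\frac1NS_L(h_K)$ satisfies $V_1(L,K)^N\ge V(L)^{N-1}V(K)$, with equality only if $K,L\in\K$ are homothetic. Every $K\in\K$ contains a Euclidean ball of radius $V(K)/S(K)$. Hence a sequence in $\K$ whose surface areas are bounded from above and whose volumes are bounded away from $0$ has, after translations, a subsequence converging in $\K$.

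For $u\in\Sp$, let
\[
W(K,u)=\{w\in\R^N:\ h_K(u+\varepsilon w)+h_K(u-\varepsilon w)=2h_K(u)\ \text{for some }\varepsilon>0\}.
\]
This is the linear hull of the touching cone of $K$ at $u$, see \cite[Section 2.2]{Schneider}. For $u\in E$, the corresponding space for $P_EK$ is clearly $W(K,u)\cap E$. We shall use the following theorem of Schneider \cite[Theorem 4.5.3]{Schneider}:
\begin{equation}\label{support}
\operatorname{supp}S_i(K,\cdot)=\overline{\{u\in\Sp:\ \dim W(K,u)\le N-i\}}.
\end{equation}
We say that $K$ is a \emph{tangential body of $B$} if $B\subset K$ and $h_K=1$ on $\operatorname{supp}S_K$.

If $\varphi\in C^\infty(\Sp)$, then $c+\varphi$ is a support function for all large $c$. Since mixed volumes extend multilinearly to differences of support functions, there are well-defined polynomials in $t$,
\begin{equation}\label{poly}
\begin{split}
V(h_K+t\varphi)&=V(K)+tS_K(\varphi)+\tfrac{t^2}2V_K''(\varphi)+\cdots,\\
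V_M\big((h_K+t\varphi)|_E\big)&=V_M(P_EK)+tS_{P_EK}(\varphi)+\tfrac{t^2}2V_{K,E}''(\varphi)+\cdots.
\end{split}
\end{equation}
Their coefficients are continuous in $(K,E)$. If $h_K+t\varphi=h_L$ for some $L\in\K$, their values are $V(L)$ and $V_M(P_EL)$. Finally, let
\[
a_K(E)=V_M(P_EK)\qquad\text{and}\qquad d\mu_K(E)=\frac{a_K(E)^{-n}\,dE}{\int_Ga_K(F)^{-n}\,dF}.
\]
The function $a_K(E)$ is positive and continuous on $\K\times G$, so $\Gamma$ is continuous on $\K$.

\section{The $n$th order projection body over $\F$}\label{sec-body}

For $K\in\K$ and $E\in G$, define the measures
\[
\ell_K=\frac{S_K}{V(K)}\qquad\text{and}\qquad\ell_{K,E}=\frac{S_{P_EK}}{a_K(E)}.
\]

\begin{definition}
The $n$th order projection body of $K\in\K$ is the convex body $\Pi K\subset M_{n,n}(\F)$ with support function $h_{\Pi K}(\pmb x)=\int_\Sp|u^*\pmb x|\,d\ell_K(u)$. The compact convex set $\Pi(P_EK)$ is defined in the same way from $\ell_{K,E}$.
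\end{definition}

For $\F=\R$, the body $\frac1n\Pi K$ is the body $\Pi^n_{\phi,Q}K$ of \cite{ZYZ} with $\phi(t)=t$ and $Q$ the unit ball. For a finite signed measure $\ell$ on $\Sp$, let
\[
T(\ell)=\int_\Sp uu^*\,d\ell(u)\qquad\text{and}\qquad\|\ell\|^2=\ell(1)^2+|T(\ell)|^2 .
\]
At $\pmb x=I_n$, the function $\pmb x\mapsto|u^*\pmb x|$ has value $1$ and gradient $uu^*$. So $\ell_K(1)=h_{\Pi K}(I_n)$, and $T(\ell_K)$ is the support point of $\Pi K$ in the direction $I_n$. The same holds for $\Pi(P_EK)$.

Fix an orthonormal basis $(\pmb q_\alpha)_{\alpha\ge1}$ of the Hermitian matrices, and define the test functions
\begin{equation}\label{test}
\varphi_0=1,\qquad\varphi_\alpha(u)=\pmb q_\alpha\bullet uu^*\quad(\alpha\ge1).
\end{equation}
Then $\|\ell\|^2=\sum_{\alpha\ge0}\ell(\varphi_\alpha)^2$. We say that $K$ is in \emph{Petty position} if $T(\ell_K)=\frac1n\ell_K(1)I_n$.

\begin{proposition}\label{rank}
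For $K\in\K$ and $E\in G$, one has $\|\ell_{K,E}\|^2\ge\frac{m+1}m\,\ell_{K,E}(1)^2$. Every $K\in\K$ has an image under $GL(n,\F)$ in Petty position, and in that position $\|\ell_K\|^2=\frac{n+1}n\,\ell_K(1)^2$.
\end{proposition}

\begin{proof}
The first claim follows from $\ell_{K,E}(1)=T(\ell_{K,E})\bullet P_E\le\sqrt m\,|T(\ell_{K,E})|$.

For $g\in GL(n,\F)$ with $\det g=1$, one has $S(gK)=V(K)h_{\Pi K}(g^{-1})$. As $h_{\Pi K}$ is a norm, the minimum over such $g$ is attained. After replacing $K$ by its image, it is attained at $I_n$. Then the Hermitian matrix $T(\ell_K)$ is orthogonal to all Hermitian matrices of trace zero. Since its trace is $\ell_K(1)$, the body $K$ is in Petty position. The last formula is immediate.
\end{proof}

To measure how far $K$ is from an $\F$-ellipsoid, let
\[
r(K)=\max\{(\det g)^{1/N}:\ x+gB\subset K,\ x\in\F^n,\ g\in GL(n,\F)\},\qquad\theta(K)=\log\frac{V(K)}{\kappa_Nr(K)^N}.
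\]
By polar decomposition, $g$ may be taken to be Hermitian and positive definite. The function $r$ is monotone, translation invariant and homogeneous of degree one, hence continuous on $\K$. Thus $\theta$ is continuous, nonnegative and invariant under invertible $\F$-affine maps. It vanishes exactly at the $\F$-ellipsoids.

\begin{proposition}\label{inradius}
Let $K\in\K$ be in Petty position with $r(K)=1$.

{\rm(i)} One has $\ell_K(1)\le N$. If equality holds, a translate of $K$ is a tangential body of $B$.

{\rm(ii)} There is a positive measure $\rho$ on $\Sp$ that annihilates linear functions and satisfies $\rho(h_K)=1$, $1\le\rho(1)\le N$ and $\rho(h_L)\ge r(L)$ for all $L\in\K$.
\end{proposition}

\begin{proof}
After a translation, $gB\subset K$ with $g$ positive definite and $\det g=1$.

(i) Since $h_K(u)\ge|gu|\ge\langle gu,u\rangle$, the inequality of arithmetic and geometric means gives
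\[
N=\ell_K(h_K)\ge g\bullet T(\ell_K)=\frac{\Tr g}{N}\,\ell_K(1)\ge\ell_K(1).
\]
Equality forces $g=I_n$ and $h_K=1$ on $\operatorname{supp}S_K$.

(ii) For a positive function $f\in C(\Sp)$, let $r(f)$ be the supremum of $(\det g)^{1/N}$ over all $x$ and all positive definite $g$ with $h_{x+gB}\le f$. This extends $r$, and it is positive, monotone and homogeneous of degree one. It is concave, by the inclusion $(g+g')B\subset gB+g'B$ and Minkowski's determinant inequality. Being locally bounded, it has a supergradient $\rho\in C(\Sp)^*$ at $h_K$. Homogeneity gives $\rho(h_K)=1$, and then $\rho(f)\ge r(f)>0$ for all positive $f$. So $\rho$ is a positive measure. As $r(h_K+\langle x,\cdot\rangle)=1$ for small $x$, it annihilates linear functions. Therefore $\rho(h_L)\ge r(L)$ for every $L\in\K$, and $L=B$ gives $\rho(1)\ge1$. By (i), $K$ contains a ball of radius $1/N$, whence $\rho(1)\le N\rho(h_K)=N$.
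\end{proof}

We next show that the functions \eqref{test} are well suited to second variations of volumes. Let $\nabla$ be the spherical gradient. A quadratic form $\Q$ on $C^\infty(\Sp)$ will be called \emph{of Minkowski type} if
\begin{equation}\label{mtype}
\Q(\varphi)=\int_\Sp\big(\varphi^2\Tr\A-\langle\A\nabla\varphi,\nabla\varphi\rangle\big)\,d\sigma,
\end{equation}
where $\sigma$ is a finite positive measure and $\A$ is a $\sigma$-integrable field of real symmetric $N\times N$ matrices with $\A(u)u=o$. No sign is imposed on $\A$, so these forms constitute a vector space.

\begin{proposition}\label{trace}
{\rm(i)} For every $K\in\K$, the forms $V_K''$ and $\int_Ga_K(E)^{-1}V''_{K,E}\,d\mu_K(E)$ are of Minkowski type.

{\rm(ii)} Let $\Q$ be of Minkowski type, and suppose that $\Q(\varphi)\le C\|\varphi\|_\infty^2$ for some constant $C$ and all $\varphi\in C^\infty(\Sp)$. Then $\sum_{\alpha\ge0}\Q(\varphi_\alpha)\ge0$.
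\end{proposition}

\begin{proof}
(i) Let $K$ be smooth, and let $\A(u)\ge0$ be the cofactor matrix of $D^2h_K(u)$ on $u^\perp$. Then $V_K''(\varphi)=\int_\Sp\varphi\Tr\big(\A(\nabla^2\varphi+\varphi I)\big)\,du$. Since $\A$ is divergence free, integration by parts gives \eqref{mtype}. The same applies in each $E$ (with $V''_{K,E}=0$ if $M=1$), and we may integrate over $E$. Thus both forms are given by positive semidefinite matrix measures $\A\,d\sigma$, whose total traces are the values of the forms at $\varphi=1$. For general $K$, approximate by smooth bodies. The forms converge pointwise, so the matrix measures are bounded, and weak limits along a subsequence give the claim.

(ii) For $\chi\in C^\infty(\Sp)$, $e\in\R^N$ and $s>0$, a direct computation using $\A u=o$ yields
\[
\Q\big(\chi\cos(s\langle e,\cdot\rangle)\big)+\Q\big(\chi\sin(s\langle e,\cdot\rangle)\big)=\Q(\chi)-s^2\int_\Sp\chi^2\langle\A e,e\rangle\,d\sigma .
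\]
The left side is bounded from above as $s\to\infty$. Hence $\A\ge0$ almost everywhere.

Now $\sum_\alpha\varphi_\alpha^2=1+|uu^*|^2=2$. If $e\perp u$, then $u^*e$ is purely imaginary, and so
\[
\sum_\alpha\langle\nabla\varphi_\alpha(u),e\rangle^2=|eu^*+ue^*|^2=2|e|^2+2\re\big((u^*e)^2\big)=2|e|^2-2|u^*e|^2\le2|e|^2 .
\]
Since $\A\ge0$, it follows that $\sum_\alpha\langle\A\nabla\varphi_\alpha,\nabla\varphi_\alpha\rangle\le2\Tr\A$. This proves (ii).
\end{proof}

\section{Affine invariance and existence of maximizers}\label{sec-exist}

We first recall why $\Gamma$ is affine invariant (see \cite{Grinberg,SW}), as we also need to know how $\mu_K$ transforms. Let $g\in GL(n,\F)$. From $P_Eg^*=(g|_E)^*P_{gE}$, one gets $a_{g^*K}(E)=\Delta(g,E)a_K(gE)$. The tangent space of $G$ at $E$ is $\operatorname{Hom}_\F(E,\F^n/E)$, so the map $E\mapsto gE$ has Jacobian
\[
\Big(\frac{\det g}{\Delta(g,E)}\Big)^m\Delta(g,E)^{-(n-m)}=(\det g)^m\Delta(g,E)^{-n}.
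\]
Consequently, $\Gamma(g^*K)=\Gamma(K)$, and $E\mapsto gE$ maps $\mu_{g^*K}$ to $\mu_K$. Translation invariance is obvious.

Over $\mathbb C$ and $\mathbb H$, the set $\K$ is not compact modulo $\F$-affine maps. The next proposition makes up for this.

\begin{proposition}\label{compact}
For each $c>0$, there is a compact subset of $\K$ that contains an $\F$-affine image of every $K\in\K$ with $\Gamma(K)\ge c$. In particular, $\Gamma$ attains its maximum on $\K$.
\end{proposition}

\begin{proof}
We first show that, after an $\F$-linear map,
\begin{equation}\label{balanced}
\int_GP_E\,d\mu_K(E)=\frac mnI_n .
\end{equation}
Consider $\Lambda(g)=\int_G\log\Delta(g,E)\,d\mu_K(E)$ for $g\in GL(n,\F)$ with $\det g=1$. Let $s_1\ge\dots\ge s_N$ be the real singular values of $g$. Let $F\in G$ be spanned by eigenvectors of $g^*g$ for its $m$ largest eigenvalues over $\F$. By the Cauchy--Binet formula,
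\[
\Delta(g,E)\ge s_1\cdots s_M\,\Delta(P_F,E)\ge s_1^{(N-M)/(N-1)}\Delta(P_F,E).
\]
The second inequality holds because $i\mapsto\log(s_1\cdots s_i)$ is concave and vanishes at $i=N$. The function $\Delta(P_F,\cdot)^2$ is real analytic and nonzero on the compact connected manifold $G$. So $\int_G|\log\Delta(P_F,E)|\,dE$ is finite, and it does not depend on $F$. As $\mu_K$ has a bounded density, $\Lambda(g)\to\infty$ when $s_1\to\infty$. Hence $\Lambda$ has a minimizer $g$. Differentiating $\Lambda(e^{t\pmb q}g)$ gives $\int_G\Tr(\pmb qP_{gE})\,d\mu_K(E)=0$ for all Hermitian $\pmb q$ of trace zero. This is \eqref{balanced} for the body $(g^*)^{-1}K$.

Assume now \eqref{balanced} and $V(K)=1$. By John's theorem in $\R^N$, after a translation, $se^XB\subset K\subset Nse^XB$. Here $X$ is a real symmetric $N\times N$ matrix with $\Tr X=0$, and $1/N\le s\kappa_N^{1/N}\le1$. It suffices to bound $X$ in terms of $c$. Put
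\[
D(X,E)=\log\Delta(e^X,E)-\Tr(XP_E).
\]
One has $a_K(E)\ge\kappa_Ms^M\Delta(e^X,E)$, and $\int_G\Tr(XP_E)\,d\mu_K=0$ by \eqref{balanced}. Let $f=a_K^{-n}/\Gamma(K)$ be the density of $\mu_K$. By Jensen's inequality, with $C$ depending only on $n,m,p$,
\[
\log\Gamma(K)=\int_G\log\frac{a_K^{-n}}f\,d\mu_K\le C+\int_G\log\frac{e^{-nD(X,\cdot)}}f\,d\mu_K\le C+\log\int_Ge^{-nD(X,E)}\,dE .
\]
It remains to show that the last integral tends to $0$ as $|X|\to\infty$, where $|\cdot|$ is now the real Hilbert--Schmidt norm.

For a real symmetric $Y$, the Cauchy--Binet formula writes $\Delta(e^{tY},E)^2$ as a positive combination of exponentials in $t$. So $t\mapsto D(tY,E)$ is convex. Expanding the determinant gives
\[
D(tY,E)=t^2|P_{E^\perp}YP_E|^2+O(t^3).
\]
Thus $D(tY,E)$ is nonnegative and nondecreasing for $t\ge0$, and it tends to $\infty$ unless $YE\subset E$.

Suppose that $Y\neq0$ and $\Tr Y=0$. We claim that $YE\subset E$ only for a null set of $E$. Otherwise, by analyticity, this holds for all $E\in G$. Taking intersections, $Y$ preserves every $\F$-line, so $Yx=x\lambda(x)$ with $\lambda(x)\in\F$. Additivity gives $\lambda(x)=\lambda(x+y)=\lambda(y)$ whenever $x,y$ are independent over $\F$. Hence $\lambda$ is constant, and it is real because $Y$ has a real eigenvalue. This contradicts the choice of $Y$.

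Finally, let $X_l=t_lY_l$ with $t_l\to\infty$ and $|Y_l|=1$. Passing to a subsequence, assume that $Y_l\to Y$. Then $\liminf_lD(X_l,E)\ge D(tY,E)$ for every $t>0$. So $D(X_l,E)\to\infty$ for almost all $E$, and dominated convergence completes the proof.
\end{proof}

\section{First and second variations at a maximizer}\label{sec-var}

A maximizer is not known in advance to be smooth, and $h_K+t\varphi$ need not be a support function for any $t\ne0$. We show in this section that the usual first and second order conditions hold nevertheless. The following lemma is a form of the regularity theorem in \cite{LP}; we include a short proof.

\begin{lemma}\label{rolling}
Let $K\in\K$. Suppose that there is a constant $C$ such that
\[
S(K)-S(K')\le C\big(V(K)-V(K')\big)
\]
for all convex bodies $K'\subset K$ sufficiently close to $K$. Then $K=L+tB$ for some $L\in\K$ and $t>0$.
\end{lemma}

\begin{proof}
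Assume that $r_0B\subset K\subset R_0B$. For $0<t<r_0$, let $L=\{x:x+tB\subset K\}$ and $K'=L+tB\subset K$. Let $\pi$ be the nearest point map onto $L$ and $d(x)=|x-\pi(x)|$. Since $(1-t/r_0)K\subset L$, we have $d\le tR_0/r_0$ on $K$. The vector field
\[
X(x)=\frac{x-\pi(x)}{\max\{d(x),t\}}
\]
is Lipschitz, satisfies $|X|\le1$, and is the outer unit normal on $\partial K'$. By the divergence theorem,
\begin{equation}\label{gauss}
S(K)-S(K')\ge\int_{K\setminus K'}\operatorname{div}X\,dx .
\end{equation}

Let $x\in K\setminus K'$ be a point where $\pi$ is differentiable, and put $y=\pi(x)$ and $u=X(x)$. As $y\in\partial L$, the ball $y+tB$ touches $\partial K$ at some point $y+tw$ with $w\in\Sp$. Then $h_L(w)+t\le h_K(w)=\langle y,w\rangle+t$, so $w$ is an outer normal of $L$ at $y$, as is $u$. We have $w\neq u$, because $h_K(u)\ge\langle x,u\rangle>\langle y,u\rangle+t$. We also have $w\ne-u$, because $L$ has interior points.

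Now $\pi(x+sw)=\pi(x+su)=y$ for $s\ge0$. So $D\pi(x)$ vanishes on the plane spanned by $u$ and $w$. If $e$ is a unit vector in this plane orthogonal to $u$, then $\partial_eX(x)=e/d(x)$. Outside $K'$, the field $X$ is the gradient of the convex function $d$. Hence $\operatorname{div}X(x)\ge1/d(x)\ge r_0/(tR_0)$. By \eqref{gauss},
\[
S(K)-S(K')\ge\frac{r_0}{tR_0}\big(V(K)-V(K')\big).
\]
For small $t$, the hypothesis then forces $K=K'$.
\end{proof}

Let $\Psi:\R\to\R$ be smooth, bounded and nondecreasing. Let $\rho$ be a nonzero finite positive measure on $\Sp$ that annihilates linear functions. For $L\in\K$, define
\begin{equation}\label{def-G}
\G(L)=\log\Gamma(L)+\Psi\big(\theta_\rho(L)\big),\qquad\theta_\rho(L)=\log\frac{V(L)}{\kappa_N\rho(h_L)^N}.
\end{equation}
For $K\in\K$ and $\varphi\in C^\infty(\Sp)$, replace $V(L)$ and $a_L(E)$ in \eqref{def-G} by the polynomials \eqref{poly}, and $\rho(h_L)$ by $\rho(h_K+t\varphi)$. This gives a smooth function of $t$ near $0$. Denote its first two derivatives at $0$ by $\G_K'(\varphi)$ and $\G_K''(\varphi)$. They are continuous in $K$.

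\begin{proposition}\label{variation}
If $K$ maximizes $\G$ on $\K$, then $\G_K'(\varphi)=0$ and $\G_K''(\varphi)\le0$ for all $\varphi\in C^\infty(\Sp)$.
\end{proposition}

\begin{proof}
For $\delta>0$ and $L\in\K$, let
\[
\mathcal P_\delta(L)=\log\big(V_1(L,K)+\delta S(L)\big)-\frac{N-1}N\log V(L).
\]
The functional $\G-\delta\mathcal P_\delta$ is continuous and invariant under translations and dilations. It tends to $-\infty$ as $S(L)\to\infty$ with $V(L)$ fixed. So it has a maximizer $K_\delta$, which we take with the same volume and centroid as $K$. Since $\G(K_\delta)\le\G(K)$, we have $\mathcal P_\delta(K_\delta)\le\mathcal P_\delta(K)$, that is,
\[
V_1(K_\delta,K)+\delta S(K_\delta)\le V(K)+\delta S(K).
\]
Minkowski's inequality gives $V_1(K_\delta,K)\ge V(K)$. Hence $S(K_\delta)\le S(K)$, and $V_1(K_\delta,K)\to V(K)$ as $\delta\to0$. By compactness and the equality case of Minkowski's inequality, $K_\delta\to K$.

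Fix $\delta$, let $K'\subset K_\delta$ be a convex body close to $K_\delta$, and put $v=V(K_\delta)-V(K')$. The quantities $a_L(E)$, $\rho(h_L)$, $V_1(L,K)$ and $S(L)$ are monotone in $L$, and $\Psi$ is nondecreasing and locally Lipschitz. So there are $c,C>0$, independent of $K'$, such that
\[
\G(K')\ge\G(K_\delta)-Cv\quad\text{and}\quad\mathcal P_\delta(K')\le\mathcal P_\delta(K_\delta)-c\big(S(K_\delta)-S(K')\big)+Cv .
\]
By maximality, $K_\delta$ satisfies the hypothesis of Lemma \ref{rolling}, and therefore has a ball as a summand. It follows that $h_{K_\delta}+t\varphi$ is a support function for all $t$ in a neighborhood of $0$.

Along this family, $\G-\delta\mathcal P_\delta$ has zero first derivative and nonpositive second derivative at $t=0$. The corresponding derivatives of $\mathcal P_\delta$ are rational expressions in mixed volumes, and they stay bounded as $\delta\to0$ because $K_\delta\to K$. Thus $\G'_{K_\delta}(\varphi)=O(\delta)$ and $\G''_{K_\delta}(\varphi)\le O(\delta)$. Letting $\delta\to0$ completes the proof.
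\end{proof}

The case $\Psi=0$ shows that every maximizer $K$ of $\Gamma$ satisfies the identity of measures
\begin{equation}\label{EL}
m\,\ell_K=n\int_G\ell_{K,E}\,d\mu_K(E).
\end{equation}
In particular, $m\,\Pi K=n\int_G\Pi(P_EK)\,d\mu_K(E)$.

\section{Area measures of projections and tangential bodies}\label{sec-tang}

For $\F=\R$, the average of $S_{P_EK}$ over $E\in G$ is a multiple of $S_{M-1}(K,\cdot)$. This fails over $\mathbb C$ and $\mathbb H$, where every $E$ containing $u$ also contains $u\F$. The following weaker statement is enough for our purpose.

\begin{proposition}\label{null}
Let $K\in\K$ and let $U\subset\Sp$ be open. If $\int_GS_{P_EK}(U)\,dE=0$, then $S_{M-1}(K,U)=0$.
\end{proposition}

\begin{proof}
Put $k=M-1$. Let $\mathcal Z$ be the set of pairs $(y,\zeta)$, where $y\in\R^N\setminus\{o\}$ and $\zeta$ is a unit simple $k$-vector in $y^\perp$. We construct a measure $\nu$ on $\mathcal Z$ that refines $S_k(K,\cdot)$, and show that it has no mass over the cone $\widehat U=\{su:s>0,\ u\in U\}$.

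\smallskip\noindent\emph{Step 1: the measure $\nu$.}
First let $K$ be smooth. Choose, measurably in $y$, an orthonormal basis of $y^\perp$ consisting of eigenvectors of $R(y)=D^2h_K(y)$. For a set $I$ of $k$ indices, let $\zeta_I(y)$ be the wedge product of the corresponding eigenvectors and $r_I(y)\ge0$ the product of their eigenvalues. Then $\Lambda^kR=\sum_Ir_I\,\zeta_I\otimes\zeta_I$. Define
\[
\int f\,d\nu=\int_{\R^N}\sum_Ir_I(y)f(y,\zeta_I(y))\,dy .
\]
Let $\omega(y,\zeta)$ be the mean of $|(\Lambda^kP_E)\zeta|^2$ over all $E\in G$ containing $y$. This is a continuous function on $\mathcal Z$. For $\chi\in C_c(\R^N\setminus\{o\})$, put $\bar\chi(u)=\int_0^\infty\chi(su)s^{N-1-k}\,ds$. At $u\in\Sp\cap E$, the density of $S_{P_EK}$ is the determinant of the form $R(u)$ on $E\cap u^\perp$, which equals $\sum_Ir_I|(\Lambda^kP_E)\zeta_I|^2$. Hence, with constants $c_1,c_2>0$ independent of $K$,
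\begin{equation}\label{marginals}
\int\chi(y)\,d\nu=c_1\int_\Sp\bar\chi\,dS_k(K,\cdot),\qquad\int\chi(y)\,\omega(y,\zeta)\,d\nu=c_2\int_GS_{P_EK}(\bar\chi)\,dE .
\end{equation}

Let $e_1,\dots,e_N$ be an orthonormal basis of $\R^N$. For constant vectors $b_1,\dots,b_k$, one has $\Lambda^kR\,(b_1\wedge\dots\wedge b_k)=D(\partial_{b_1}h_K)\wedge\dots\wedge D(\partial_{b_k}h_K)$, which is a closed form. So $\sum_ie_i\wedge(\partial_i\Lambda^kR)\beta=0$ for every $k$-vector $\beta$. Now let $\beta(y)$ be a smooth $k$-vector field, and $\Omega(y)$ a smooth $(k+1)$-vector field with compact support in $\R^N\setminus\{o\}$. Integrating $\sum_i\partial_i\langle e_i\wedge\Lambda^kR\,\beta,\Omega\rangle$ over $\R^N$ gives
\begin{equation}\label{closed}
\sum_{i=1}^N\int\Big(\langle e_i\wedge\zeta,\partial_i\Omega\rangle\langle\zeta,\beta\rangle+\langle e_i\wedge\zeta,\Omega\rangle\langle\zeta,\partial_i\beta\rangle\Big)\,d\nu(y,\zeta)=0 .
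\end{equation}

For general $K$, take smooth bodies converging to $K$. By \eqref{marginals}, their measures are locally bounded, so a subsequence converges vaguely to a positive measure $\nu$ on $\mathcal Z$. Both \eqref{marginals} and \eqref{closed} pass to the limit. Below, ``almost everywhere'' refers to the restriction of $\nu$ to $\{y\in\widehat U\}$. By \eqref{marginals}, it suffices to show that this restriction is zero. Suppose that it is not.

\smallskip\noindent\emph{Step 2: the vertical rank.}
For $(y,\zeta)\in\mathcal Z$, let $Z$ be the $k$-plane of $\zeta$, and put $H=(y\F)^\perp$ and $Z_0=Z\cap H$. We call $k-\dim Z_0$ the \emph{vertical rank} of $(y,\zeta)$. It is the dimension of the projection of $Z$ to $y\im\F$, so it is at most $p-1$.

If it equals $p-1$, then $\omega(y,\zeta)>0$. Indeed, in this case $\dim Z_0=p(m-1)$. Among the $(n-m)$-dimensional $\F$-subspaces $F$ of $H$, those containing a given real line form a submanifold of codimension $p(m-1)$. The real lines in $Z_0$ depend on only $p(m-1)-1$ parameters, so some $F$ satisfies $F\cap Z=F\cap Z_0=\{o\}$. Then $E=F^\perp$ belongs to $G$ and contains $y$, and $P_E$ is injective on $Z$.

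By the hypothesis and \eqref{marginals}, $\omega=0$ almost everywhere. So the essential maximum $j$ of the vertical rank satisfies $0\le j\le p-2$. For $p=1$, this is already a contradiction. Let $p\in\{2,4\}$ and $q=k-j\ge1$.

\smallskip\noindent\emph{Step 3: an invariance of $Z_0$.}
Fix orthonormal elements $\xi_0,\dots,\xi_j$ of $\im\F$. Let $J_ax=x\xi_a$, a skew-symmetric map of $\R^N$ preserving $H$. Let $\omega_a$ be the bivector with $\langle\omega_a,x\wedge z\rangle=\langle J_ax,z\rangle$. Put $v_a=J_ay$ and $\pmb v_a=(-1)^av_0\wedge\dots\wedge\widehat{v_a}\wedge\dots\wedge v_j$. For a constant $(q-1)$-vector $\gamma$ and $0\le\chi\in C_c^\infty(\widehat U)$, we apply \eqref{closed} to
\[
\beta=(-1)^{q-1}\gamma\wedge v_0\wedge\dots\wedge v_j\qquad\text{and}\qquad\Omega=\chi\sum_{a=0}^j\omega_a\wedge\gamma\wedge\pmb v_a .
\]
Note that $\partial_i\beta=\sum_aJ_ae_i\wedge\gamma\wedge\pmb v_a$. Since the vertical rank is at most $j$, we have $\langle\zeta,\beta\rangle=0$ almost everywhere. Where the vertical rank is less than $j$, also $\langle\zeta,\partial_i\beta\rangle=0$.

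Consider a point of vertical rank $j$. Write $\zeta=\zeta_0\wedge\zeta_1$, where $\zeta_0=z_1\wedge\dots\wedge z_q$ for an orthonormal basis of $Z_0$. Put
\[
c_a=\langle\zeta_1,\pmb v_a\rangle,\qquad J=\sum_ac_aJ_a,\qquad\omega_J=\sum_ac_a\omega_a .
\]
The vectors $v_a$ are orthogonal to $H$. Hence, for $\eta_0\in\Lambda^sH$ and $\eta\in\Lambda^s\R^N$,
\begin{equation}\label{block}
\langle\eta_0\wedge\zeta_1,\eta\wedge\pmb v_a\rangle=c_a\langle\eta_0,\eta\rangle .
\end{equation}
Define $z_\gamma\in Z_0$ by $\langle z_\gamma,x\rangle=\langle\zeta_0,x\wedge\gamma\rangle$. By \eqref{block}, $\langle\zeta,\partial_i\beta\rangle=\langle z_\gamma,Je_i\rangle$, and so $\sum_i\langle\zeta,\partial_i\beta\rangle e_i=-Jz_\gamma\in H$. Using \eqref{block} again, the integrand in \eqref{closed}, summed over $i$, equals
\[
-\chi\,\langle Jz_\gamma\wedge\zeta_0,\ \omega_J\wedge\gamma\rangle .
\]

This is a quadratic form in $\gamma$. We compute its trace in the basis of $\Lambda^{q-1}\R^N$ induced by an orthonormal basis of $\R^N$ that extends $z_1,\dots,z_q$. Up to sign, the only basis elements with $z_\gamma\neq o$ are the $\gamma_b\in\Lambda^{q-1}Z_0$ with $z_b\wedge\gamma_b=\zeta_0$, and for these $z_{\gamma_b}=z_b$. With $w_b=P_{Z_0^\perp}Jz_b$,
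\[
-\langle Jz_b\wedge\zeta_0,\omega_J\wedge\gamma_b\rangle=-\langle w_b\wedge z_b\wedge\gamma_b,\omega_J\wedge\gamma_b\rangle=-\langle Jw_b,z_b\rangle=|w_b|^2 .
\]
Summing \eqref{closed} over a fixed orthonormal basis of $\Lambda^{q-1}\R^N$, we see that $\chi\sum_b|w_b|^2$ has integral zero over the set of vertical rank $j$. Therefore $JZ_0\subset Z_0$ almost everywhere on this set, which has positive measure. Here $J$ is right multiplication by $\xi=\sum_ac_a\xi_a$.

\smallskip\noindent\emph{Step 4: a dimension count.}
If $j=0$, then $c_0=\pm1$. If $j=2$, then $p=4$ and the $\pmb v_a$ form a basis of $\Lambda^2(y\im\mathbb H)$, so some $c_a$ is nonzero. In both cases, a multiple of $J$ is a complex structure on $Z_0$. This is impossible, since $\dim Z_0=M-1-j$ is odd.

If $j=1$, then $p=4$, and the vector $\zeta_1$ has projection $yw$ to $y\mathbb H$, with $0\ne w\in\im\mathbb H$. So $\xi=|y|^2\big(\langle w,\xi_1\rangle\xi_0-\langle w,\xi_0\rangle\xi_1\big)$. Let $(\xi_0,\xi_1)$ run over the three pairs of standard imaginary units. The resulting elements $\xi$ span the plane orthogonal to $w$ in $\im\mathbb H$, and hence generate the algebra $\mathbb H$. Thus $Z_0$ is a quaternionic subspace. This is impossible, since $\dim Z_0=4m-2$. The proof is complete.
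\end{proof}

\begin{proposition}\label{tangential}
If a tangential body $K$ of $B$ maximizes $\Gamma$, then $K=B$.
\end{proposition}

\begin{proof}
Suppose that the open set $U=\{u\in\Sp:h_K(u)>1\}$ is nonempty. Since $S_K(U)=0$, equation \eqref{EL} and Proposition \ref{null} give $S_{M-1}(K,U)=0$. Choose $u\in U$ for which $j=\dim W(K,u)$ is smallest. By \eqref{support},
\[
j\ge N-M+2>p\qquad\text{and}\qquad S_i(K,U)=0\ \text{ for } i>N-j .
\]
In particular, $W(K,u)\not\subset u\F$. The subspaces $E\in G$ containing $u$ have intersection $u\F$. So one of them, say $E_0$, satisfies $j'=\dim(W(K,u)\cap E_0)<j$. By \eqref{support} in $E_0$, the continuous nonnegative function
\[
b(E)=\int_\Sp(h_K-1)\,dS_{M-j'}(P_EK,\cdot)
\]
is positive at $E_0$.

Let $K_t=(1-t)K+tB$. The function $h_K-1$ is nonnegative and vanishes outside $U$. So \eqref{steiner}, in $\R^N$ and in $E$, gives for $0<t\le1/2$
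\begin{align*}
\frac d{dt}V(K_t)&=-S_{K_t}(h_K-1)\ge-Ct^{j-1},\\
\frac d{dt}a_{K_t}(E)&=-S_{P_EK_t}(h_K-1)\le-2^{-M}t^{j'-1}b(E).
\end{align*}
Hence $\frac d{dt}\log\Gamma(K_t)\ge c\,t^{j'-1}-C't^{j-1}$ with $c>0$. As $j'<j$, this is positive for small $t>0$, which contradicts the maximality of $K$.
\end{proof}

\section{The isoperimetric inequality for affine quermassintegrals over $\F$}\label{sec-ineq}

We can now prove the main result.

\begin{theorem}\label{main}
Let $\F\in\{\R,\mathbb C,\mathbb H\}$ and $1\le m\le n-1$. Then
\[
\Gamma(K)\le\Gamma(B)=\frac{\kappa_{N}^m}{\kappa_{M}^n}\quad\text{for all } K\in\K.
\]
Equality holds if and only if $K$ is an $\F$-ellipsoid.
\end{theorem}

\begin{proof}
By Proposition \ref{compact}, $\Gamma$ has a maximum $\Gamma^*$, and $\theta$ has a maximum $\theta^*$ on the set of maximizers of $\Gamma$. Since $\Gamma$ is constant on the $\F$-ellipsoids, it suffices to prove that $\theta^*=0$.

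Fix $\lambda\ge1$. Let $\psi:\R\to\R$ be smooth, bounded and nondecreasing, with $\psi(t)=e^{\lambda t}$ for $t\le\theta^*+1$. For $\varepsilon>0$, Proposition \ref{compact} shows that $\log\Gamma+\varepsilon\psi(\theta)$ has a maximizer $L_\varepsilon$. Clearly $\Gamma(L_\varepsilon)\to\Gamma^*$ as $\varepsilon\to0$. Comparison with a maximizer of $\Gamma$ at which $\theta=\theta^*$ gives $\theta(L_\varepsilon)\ge\theta^*$. Modulo $\F$-affine maps, the bodies $L_\varepsilon$ stay in a compact set as $\varepsilon\to0$, and their limit points maximize $\Gamma$. Hence $\theta(L_\varepsilon)\to\theta^*$. We can therefore choose $\varepsilon$ so small that $K=K_\lambda:=L_\varepsilon$ satisfies
\begin{equation}\label{approx}
\Gamma(K)\ge\Gamma^*-\frac1\lambda,\qquad\theta^*\le\theta(K)<\theta^*+\frac1\lambda,\qquad0<\tau:=\varepsilon\psi'(\theta(K))\le1 .
\end{equation}
Note that $\varepsilon\psi''(\theta(K))=\lambda\tau$. By affine invariance, we may assume that $K$ is in Petty position and $r(K)=1$.

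Let $\rho$ be given by Proposition \ref{inradius}. Then $\theta_\rho\le\theta$ on $\K$, with equality at $K$. So $K$ maximizes the functional $\G$ in \eqref{def-G} with $\Psi=\varepsilon\psi$. Put
\[
\ell=\ell_K,\qquad\bar\ell=\int_G\ell_{K,E}\,d\mu_K(E),\qquad\eta=\ell-N\rho .
\]
Differentiating \eqref{def-G} and applying Proposition \ref{variation}, we obtain, for all $\varphi\in C^\infty(\Sp)$,
\begin{align}
0=\G_K'(\varphi)&=m\ell(\varphi)-n\bar\ell(\varphi)+\tau\eta(\varphi),\label{first}\\
0\ge\G_K''(\varphi)&=\Q(\varphi)+n(n+1)\int_G\ell_{K,E}(\varphi)^2\,d\mu_K(E)-n^2\bar\ell(\varphi)^2\notag\\
&\qquad-(m+\tau)\ell(\varphi)^2+\tau N\rho(\varphi)^2+\lambda\tau\eta(\varphi)^2,\label{second}
\end{align}
where
\[
\Q=(m+\tau)\frac{V_K''}{V(K)}-n\int_G\frac{V_{K,E}''}{a_K(E)}\,d\mu_K(E).
\]
Every term of \eqref{second} other than $\Q(\varphi)$ is bounded by a multiple of $\|\varphi\|_\infty^2$. Thus Proposition \ref{trace} applies to $\Q$, and $\sum_\alpha\Q(\varphi_\alpha)\ge0$. By Proposition \ref{rank} and Jensen's inequality,
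\[
\int_G\|\ell_{K,E}\|^2\,d\mu_K(E)\ge\frac{m+1}m\,\bar\ell(1)^2 .
\]
We sum \eqref{second} over the test functions \eqref{test}, drop nonnegative terms, and insert $n\bar\ell=m\ell+\tau\eta$ from \eqref{first}. This gives
\begin{equation}\label{key}
\lambda\tau\,\eta(1)^2\le(m+\tau)\|\ell\|^2+\|m\ell+\tau\eta\|^2-\frac{(n+1)(m+1)}{nm}\big(m\ell(1)+\tau\eta(1)\big)^2 .
\end{equation}

Regard the right side of \eqref{key} as a quadratic polynomial in $\tau$. By Proposition \ref{rank}, its constant term is
\[
m(m+1)\Big(\|\ell\|^2-\frac{n+1}n\,\ell(1)^2\Big)=0 .
\]
Its other coefficients are bounded in terms of $N$ alone, because $\ell$ and $\rho$ are positive measures of mass at most $N$. Since $0<\tau\le1$, we conclude that $\eta(1)^2\le C_N/\lambda$. By Proposition \ref{inradius}, $\eta(1)=\ell(1)-N\rho(1)\le\ell(1)-N\le0$. Hence
\begin{equation}\label{almost}
0\le N-\ell_{K_\lambda}(1)\le\sqrt{C_N/\lambda}.
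\end{equation}

Now let $\lambda\to\infty$. We have $V(K_\lambda)=\kappa_Ne^{\theta(K_\lambda)}$ and $S(K_\lambda)\le NV(K_\lambda)$. So, after translations, a sequence of the bodies $K_\lambda$ converges to some $K_\infty\in\K$. This body is in Petty position and has $r(K_\infty)=1$. By \eqref{approx} and \eqref{almost},
\[
\Gamma(K_\infty)=\Gamma^*,\qquad\theta(K_\infty)=\theta^*,\qquad\ell_{K_\infty}(1)=N .
\]
By Proposition \ref{inradius}, a translate of $K_\infty$ is a tangential body of $B$. By Proposition \ref{tangential}, this translate is $B$. Thus $\theta^*=0$, as desired.
\end{proof}

\begin{corollary}\label{orlicz}
Let $\phi:(0,\infty)\to\R$ be strictly increasing and such that $t\mapsto\phi(t^{-1/n})$ is strictly convex. Then, for all $K\in\K$,
\[
\int_G\phi\big(V_M(P_EK)\big)\,dE\ge\phi\Big(\kappa_M\big(V(K)/\kappa_N\big)^{m/n}\Big).
\]
Equality holds if and only if $K$ is a Euclidean ball.
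\end{corollary}

\begin{proof}
The function $f(t)=\phi(t^{-1/n})$ is strictly convex and strictly decreasing. By Jensen's inequality and Theorem \ref{main},
\[
\int_Gf\big(a_K(E)^{-n}\big)\,dE\ge f\Big(\int_Ga_K(E)^{-n}\,dE\Big)\ge f\Big(\frac{\kappa_N^m}{\kappa_M^nV(K)^m}\Big),
\]
which is the stated inequality. Equality holds exactly when $a_K$ is constant and $K=x+gB$ with $g$ Hermitian and positive definite. In that case, $a_K(E)=\kappa_M\Delta(g,E)$. Taking $E$ spanned by eigenvectors, we see that the $m$ largest and the $m$ smallest eigenvalues of $g$ have the same product. Since $m<n$, the matrix $g$ is a multiple of $I_n$. Conversely, balls give equality.
\end{proof}

The corollary applies, for instance, to $\phi(t)=\log t$ and to $\phi(t)=t^q/q$ for every nonzero $q>-n$.

\end{document}
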